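\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{palatino}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title[Embeddings of sub-Riemannian manifolds into Carnot groups]{Lipschitz extensions and bi-Lipschitz embeddings of sub-Riemannian manifolds into Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\jet}{\mathrm{j}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\dist}{\operatorname{dist}}
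\newcommand{\diam}{\operatorname{diam}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
We show that every compact subset of a smooth sub-Riemannian manifold of step at most $s$ admits a bi-Lipschitz embedding into a Carnot group of step at most $s$. No assumption is made on the rank or on the singular set. For compact equiregular manifolds, the embedding can moreover be chosen smooth and length-preserving, which gives a sub-Riemannian counterpart of Nash's theorem. The main tool is an extension theorem of Whitney type: every Carnot group lies in a larger one, of the same step, into which Lipschitz maps can be extended from arbitrary subsets of a given doubling space.
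\end{abstract}

\maketitle

\section{Introduction}

This paper is about the embedding problem for sub-Riemannian manifolds. By a \emph{sub-Riemannian manifold} we mean a connected smooth manifold $M$ together with smooth vector fields $W_1,\ldots,W_m$ whose iterated brackets span every tangent space. It carries the distance
\begin{equation}\label{eq:CC}
d(x,y):=\inf\Big\{\int_0^1|a(t)|\,dt:\ \dot\gamma=\sum_{j=1}^m a_jW_j(\gamma),\ \gamma(0)=x,\ \gamma(1)=y\Big\}.
\end{equation}
The \emph{horizontal spaces} $H_x:=\mathrm{span}\{W_j(x)\}$ may have varying dimension; see \cite{ABB} for background. The structure has \emph{step at most $s$} at $x$ if the brackets of length at most $s$ span $T_xM$. It is \emph{equiregular} if, for every $i$, the dimension of the span of the brackets of length at most $i$ is constant.

Compact Riemannian manifolds embed into Euclidean spaces, smoothly and isometrically \cite{Nash}. For bi-Lipschitz embeddings, this breaks down already for a ball in the Heisenberg group $\He^1$, as Semmes \cite{Semmes} deduced from Pansu's differentiability theorem \cite{Pansu}. The flat models of sub-Riemannian geometry are the Carnot groups, and one is led to ask whether they can replace Euclidean spaces as universal targets. As far as we know, this was open even locally, and even for equiregular structures as soon as the step exceeds two. We answer the question for all smooth structures.

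\begin{thm}[Bi-Lipschitz embedding]\label{t:main}
Let $K$ be a compact subset of a sub-Riemannian manifold which has step at most $s$ at every point of $K$. Then $(K,d)$ admits a bi-Lipschitz embedding into a Carnot group of step at most $s$.
\end{thm}

The bound on the step is sharp, and in general the embedding cannot be $C^1$, see Remark \ref{r:sharp}. In the absence of singular points, one can say more.

\begin{thm}[Smooth isometric embedding]\label{t:nash}
Let $M$ be a compact equiregular sub-Riemannian manifold of step at most $s$. Then there exist a Carnot group $\G$ of step at most $s$ and a smooth embedding $F:M\to\G$ which is bi-Lipschitz, and whose differential maps every $H_x$ isometrically into the horizontal bundle of $\G$.
\end{thm}

Earlier results are of three kinds. First, there are embeddings that respect horizontal directions or lengths, but not necessarily distances. Le Donne \cite{LeDonne} constructed length-preserving topological embeddings into Euclidean spaces, and D'Ambra \cite{DAmbra} proved a $C^1$ theorem of Nash type for contact manifolds. Montgomery \cite[\S 6.5.1]{Montgomery} embedded every distribution locally into a space of $1$-jets. That space has step two, so this map cannot be bi-Lipschitz for equiregular structures of higher step.

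Second, one can compare $M$ with its tangent cones. These may vary from point to point \cite{Varchenko}, so $M$ need not be locally bi-Lipschitz equivalent to a Carnot group. If almost every tangent cone is isomorphic to one fixed group, then Le Donne and Young \cite{LDY} showed that $M$ is covered, up to a null set, by countably many bi-Lipschitz images of subsets of that group. Third, some particular spaces embed into Euclidean spaces, for instance the Grushin plane \cite{Seo} and certain submanifolds of $\He^1$ \cite{CLVZ}. The doubling property alone is not enough for Theorem \ref{t:main}: Laakso-type spaces embed into no Carnot group \cite{Li,MN}.

\medskip

In Euclidean targets, embeddings are usually assembled from local pieces by means of cut-off functions and McShane's theorem. Neither tool is available in a Carnot group. Our substitute comes from the work of Di Donato and F\"assler \cite{DF} on intrinsic Lipschitz graphs in $\He^n$. They identify graphs of dimension $n$ with $1$-jets of $C^{1,1}$ functions, which can be extended by Whitney's method, and they treat graphs of lower dimension by first placing them inside an $n$-dimensional one. We apply the same two steps to an arbitrary graded group $\G$. We place $\G$ inside a group $\J_N(\G)$ of jets of $\G$-valued maps on $\R^N$, and we carry out Whitney's construction for these jets.

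\begin{thm}[Lipschitz extension]\label{t:ext}
For every $D\geq1$ there is $N\in\N$ with the following property. Every graded group $\G$ of depth at most $s$ is a homogeneous subgroup of a Carnot group $\J=\J_N(\G)$ of step at most $s$ such that, for every $D$-doubling metric space $X$ and every $E\subset X$, each $L$-Lipschitz map $f:E\to\J$ has a $CL$-Lipschitz extension $F:X\to\J$. Here $C$ depends only on $D$ and $\G$.
\end{thm}

The terminology is explained in Section \ref{s:defs}. The classical jet spaces arise from abelian groups $\G$. For scalar jets, the extension property is known with the optimal $N$ by the work of Wenger and Young \cite{WY}, combined with \cite{LS}. Classical jet spaces are metabelian, and so they do not contain all Carnot groups. Nicolussi Golo and Warhurst \cite{NGW} embedded every Carnot group into a different kind of jet space, in which the \emph{source} is noncommutative.

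\medskip

The proof of Theorem \ref{t:main} has two further ingredients. The first is a smooth map into a group of triangular matrices. It records, at each point $x$, the flag formed by the functions of a fixed finite-dimensional space that vanish at $x$ to a given weighted order. Osculating maps into flag varieties are classical, and Doubrov, Machida, and Morimoto \cite{DMM} studied their differential geometry for filtered manifolds. Our matrices also resemble the re-expansion maps in \cite{Hairer}. What we prove is a metric statement that survives near singular points: the map is bi-Lipschitz above a certain transition scale $\theta(x)$.

Below this scale, the volume of balls decays with a smaller exponent, and the second ingredient is an induction on that exponent. Theorem \ref{t:ext} is used in each step to glue the pieces. The gluing scheme follows Seo's argument for Euclidean targets \cite{Seo}, which builds on \cite{Assouad}; see also \cite{EB} for a related multiscale induction on collapsed Riemannian manifolds. We make no attempt to optimize the dimension of the target.

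\medskip

\textbf{Structure of the paper.} Jet groups are defined in Section \ref{s:defs}, and their basic estimates are collected in Section \ref{s:elementary}. Section \ref{s:extension} contains the proof of Theorem \ref{t:ext} and the gluing result. Theorems \ref{t:main} and \ref{t:nash} are proven in Section \ref{s:embedding}. In Section \ref{s:appl} we give applications to global embeddings, snowflakes, Markov convexity, and Dehn functions.

\section{Definitions}\label{s:defs}

\subsection{Doubling spaces and graded groups}
All distances are denoted by $d$, and all balls $B(x,r)$ are open. We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$ whose dependence is specified in the context, and $a\approx b$ if $a\lesssim b\lesssim a$. A metric space is \emph{$D$-doubling} if no ball of radius $2r$ contains more than $D$ points with mutual distances at least $r$. This property passes to subsets.

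A \emph{graded group of depth at most $s$} is a simply connected Lie group $\G$ whose Lie algebra has a decomposition $V_1\oplus\cdots\oplus V_s$ with $[V_i,V_j]\subset V_{i+j}$. Here $V_i=\{0\}$ for $i>s$, and some of the other layers may vanish as well. If $V_1$ generates the Lie algebra, then $\G$ is a \emph{Carnot group of step at most $s$}. Both classes are closed under finite products. We use exponential coordinates $p=(p_1,\ldots,p_s)$, so that $p^{-1}=-p$ and
\begin{equation}\label{eq:BCH}
(p\cdot q)_i=p_i+q_i+b_i(p,q).
\end{equation}
Here $b_i$ is a linear combination of iterated brackets of at least two components of $p$ and $q$ whose indices add up to $i$. The neutral element is denoted by $e$.

The \emph{dilations} $\delta_t(p):=(tp_1,\ldots,t^sp_s)$, $t\in\R$, are homomorphisms. We fix a left-invariant distance, inducing the manifold topology, with $d(\delta_tp,\delta_tq)=t\,d(p,q)$ for $t>0$, see \cite{HS}. On Carnot groups we take the sub-Riemannian distance defined by an inner product on $V_1$. In all cases
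\begin{equation}\label{eq:norm}
\|p\|:=d(p,e)\approx\max_i|p_i|^{1/i}.
\end{equation}
A \emph{homogeneous subgroup} is a closed subgroup that is invariant under dilations. An injective Lie group homomorphism that commutes with dilations is bi-Lipschitz, by \eqref{eq:norm}.

\subsection{Jet groups}
Let $\G$ be a graded group of depth at most $s$, and let $N\geq1$. Denote by $\calP$ the set of maps $P:\R^N\to\G$ such that every component $P_i$ is a polynomial of degree at most $i-1$. By \eqref{eq:BCH}, this is a group under pointwise multiplication.

\begin{definition}\label{d:jet}
The \emph{jet group} $\J_N(\G)$ is the set $\R^N\times\calP$ with the product and the dilations
\[
(\xi,P)\cdot(\xi',P'):=\big(\xi+\xi',\,P\,P'(\cdot-\xi)\big),\qquad \delta_r(\xi,P):=\big(r\xi,\,\delta_r\circ P(\cdot/r)\big),\quad r>0.
\]
We identify $p\in\G$ with $(0,p)$, where $p$ is regarded as a constant map.
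\end{definition}

\begin{remark}
If $\G=V_2=\R$, then $\calP$ consists of the affine functions and $\J_N(\G)$ is the Heisenberg group $\He^N$. Up to a change of coordinates, the $1$-jets of $C^{1,1}$ functions are then the $N$-dimensional intrinsic Lipschitz graphs considered in \cite{DF}.
\end{remark}

\section{Elementary properties of jet groups}\label{s:elementary}

In this section $\J:=\J_N(\G)$, and implicit constants may depend on $\G$ and $N$.

\subsection{Stratification and distance}

\begin{lemma}\label{l:carnot}
The group $\J$ is a Carnot group of step at most $s$, and $\G$ is a homogeneous subgroup of $\J$.
\end{lemma}

\begin{proof}
The Lie algebra of $\J$ is spanned by the standard basis $e_1,\ldots,e_N$ of $\R^N$ and the monomials $vu^\alpha$ with $v\in V_i$ and $|\alpha|\leq i-1$. The $e_l$ commute, and
\[
[e_l,vu^\alpha]=-v\,\partial_lu^\alpha,\qquad [vu^\alpha,v'u^\beta]=[v,v']u^{\alpha+\beta}.
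\]
Give $e_l$ the weight $1$ and $vu^\alpha$ the weight $i-|\alpha|\in\{1,\ldots,s\}$. This is a grading, and it induces the dilations of Definition \ref{d:jet}. A monomial $vu^\alpha$ of weight at least two is a multiple of $[e_1,vu_1u^\alpha]$, so the first layer generates. The last claim is immediate from the definition.
\end{proof}

\begin{lemma}\label{l:dist}
Let $a=(\xi,P)$ and $a'=(\xi',P')$ be points in $\J$.
\begin{enumerate}
\item We have $|\xi-\xi'|+d(P(\xi),P'(\xi))\lesssim d(a,a')$.
\item Let $r,A>0$. If $|\xi-\xi'|\leq Ar$, and $d(P(u),P'(u))\leq Ar$ whenever $|u-\xi|\leq r$, then $d(a,a')\lesssim_A r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $a^{-1}\cdot a'=(\xi'-\xi,(P^{-1}P')(\cdot+\xi))$, we may assume that $a=e$. After a dilation, we may also assume that $\|a'\|=1$ in (1) and $r=1$ in (2). Now (1) follows by compactness. Claim (2) holds because the coefficients of a polynomial of degree less than $s$ are controlled by its supremum on the unit ball.
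\end{proof}

\subsection{Jets of smooth maps}

\begin{lemma}\label{l:taylor}
Let $h:\R^N\to\G$ be smooth and $\xi\in\R^N$. There is a unique $P=T_\xi h\in\calP$ such that, for every $i$, the derivatives of $(P^{-1}h)_i$ of orders $0,\ldots,i-1$ vanish at $\xi$. Its coefficients are polynomials in $\xi$ and in the derivatives of $h$ at $\xi$ of order less than $s$.
\end{lemma}

\begin{proof}
By \eqref{eq:BCH}, $(P^{-1}h)_i=h_i-P_i+b_i(-P,h)$, and the last term involves only components with index less than $i$. The condition therefore says that $P_i$ is the Taylor polynomial of degree $i-1$ of $h_i+b_i(-P,h)$ at $\xi$. This determines $P_1,\ldots,P_s$ recursively.
\end{proof}

We call $\jet h(\xi):=(\xi,T_\xi h)\in\J$ the \emph{jet} of $h$ at $\xi$. Note that $T_\xi h(\xi)=h(\xi)$. For $a=(\xi',P')\in\J$ and $r>0$, put $(a\cdot h)(u):=P'(u)h(u-\xi')$ and $h^r(u):=\delta_rh(u/r)$. The uniqueness in Lemma \ref{l:taylor} gives
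\begin{equation}\label{eq:equiv}
\jet(a\cdot h)(\xi+\xi')=a\cdot\jet h(\xi)\qquad\text{and}\qquad\jet h^r(r\xi)=\delta_r\,\jet h(\xi).
\end{equation}

\begin{lemma}\label{l:jetlip}
Let $\mathcal H$ be a family of smooth maps $\R^N\to\G$ that is bounded in $C^s$ on every compact set, and let $B\subset\R^N$ be a ball. There is a constant $C$ such that, for all $h\in\mathcal H$ and $\xi,\xi',u\in B$,
\[
\|\jet h(\xi)\|\leq C,\qquad d(h(u),T_\xi h(u))\leq C|u-\xi|,\qquad d(\jet h(\xi),\jet h(\xi'))\leq C|\xi-\xi'|.
\]
\end{lemma}

\begin{proof}
The coefficients of $P=T_\xi h$ are uniformly bounded, which is the first estimate. Thus $P^{-1}h$ is bounded in $C^s(B)$, and Taylor's theorem gives $|(P^{-1}h)_i(u)|\lesssim|u-\xi|^i$. By \eqref{eq:norm}, this is the second estimate. Finally, let $r:=|\xi-\xi'|>0$. The second estimate, applied in a larger ball, shows that $d(T_\xi h(u),T_{\xi'}h(u))\lesssim r$ for $|u-\xi|\leq r$. Lemma \ref{l:dist} (2) now yields the third estimate.
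\end{proof}

\section{Extension results}\label{s:extension}

\subsection{Coverings of Whitney type}
The following standard construction will be used twice.

\begin{lemma}\label{l:cover}
Let $X$ be $D$-doubling, and let $\sigma:X\to[0,\infty)$ be $\frac1{20}$-Lipschitz. There are points $x_j\in\{\sigma>0\}$ with the following properties, where $r_j:=\sigma(x_j)$ and $\lambda B_j:=B(x_j,\lambda r_j)$.
\begin{enumerate}
\item $d(x_i,x_j)\geq\max\{r_i,r_j\}$ for $i\neq j$, and the balls $2B_j$ cover $\{\sigma>0\}$.
\item For every $A\geq12$, the indices can be given colours $c(j)\in\{1,\ldots,N(D,A)\}$ so that $c(i)\neq c(j)$ whenever
\begin{equation}\label{eq:neighbours}
i\neq j,\qquad\tfrac14\leq r_i/r_j\leq4,\qquad\text{and}\qquad d(x_i,x_j)\leq A\max\{r_i,r_j\}.
\end{equation}
The balls $6B_j$ of any one colour are then disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a maximal family with the separation property in (1). If $\sigma(x)>0$, then for some $j$ we have $d(x,x_j)<\max\{\sigma(x),r_j\}\leq r_j+d(x,x_j)/20$, so $x\in2B_j$. By the doubling property, the graph defined by \eqref{eq:neighbours} has degree bounded in terms of $D$ and $A$, and it can be coloured greedily. Finally,
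\begin{equation}\label{eq:sigma}
|\sigma(x)-r_j|\leq\tfrac{\lambda}{20}r_j,\qquad x\in\lambda B_j.
\end{equation}
Hence \eqref{eq:neighbours} holds if $i\neq j$ and $6B_i$ meets $6B_j$.
\end{proof}

\subsection{Extension of maps into jet groups}
Away from $E$, the extension will be of the form $x\mapsto\jet h(\Xi(x))$. Here $h$ is a smooth map that interpolates between nearby values of $f$. Since jets of smooth maps are automatically Lipschitz, the interpolation does not have to respect any horizontality constraint. The map $\Xi$ sends different colours in different directions of $\R^N$, which allows us to regard the interpolation weights as functions on $\R^N$.

\begin{proof}[Proof of Theorem \ref{t:ext}]
Let $N:=N(D,12)$ and $\J:=\J_N(\G)$. In view of Lemma \ref{l:carnot}, only the extension property has to be shown. We may assume that $L=1$, after a dilation, and that $E$ is nonempty and closed, since $\J$ is complete.

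Apply Lemma \ref{l:cover} with $\sigma:=\dist(\cdot,E)/20$ and $A=12$. On $X\setminus E$ define
\[
\psi_j:=\max\{0,3r_j-d(\cdot,x_j)\},\qquad\varphi_j:=\psi_j\Big/\sum_i\psi_i,\qquad S(x):=\{j:x\in6B_j\}.
\]
The set $S(x)$ contains at most one index of each colour. By \eqref{eq:sigma}, $r_j\approx\sigma(x)$ for $j\in S(x)$, and $\sum_i\psi_i\approx\sigma$. If $x\notin E$ and $d(x,x')\leq\sigma(x)$, then $x'\notin E$, and \eqref{eq:sigma} also gives
\begin{equation}\label{eq:partition}
\{j:\varphi_j(x)+\varphi_j(x')>0\}\subset S(x)\cap S(x'),\qquad|\varphi_j(x)-\varphi_j(x')|\lesssim\frac{d(x,x')}{\sigma(x)}.
\end{equation}

Choose $y_j\in E$ with $d(x_j,y_j)\leq21r_j$, and write $f(y_j)=(\xi_j,P_j)$. By Lemma \ref{l:dist} (1), there is $C_0\geq1$, depending only on $D$ and $\G$, such that $|\xi_i-\xi_j|\leq C_0r_j$ for $i,j\in S(x)$. Put $C_1:=4NC_0$ and
\[
\Xi(x):=\sum_i\varphi_i(x)\big(\xi_i+C_1r_ie_{c(i)}\big),\qquad\ell_j(u):=\frac{\langle u-\xi_j,e_{c(j)}\rangle}{C_1r_j}.
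\]
The colours in $S(x)$ are distinct, so
\[
|\ell_j(\Xi(x))-\varphi_j(x)|\leq\frac{C_0}{C_1}=\frac1{4N},\qquad j\in S(x).
\]
Fix a smooth function $\chi:\R\to[0,1]$ which is $0$ on $(-\infty,\frac1{3N}]$ and $1$ on $[\frac2{3N},\infty)$, and set $\chi_j:=\chi\circ\ell_j$. For $j\in S(x)$ we obtain
\begin{equation}\label{eq:chi}
\chi_j=0\text{ near }\Xi(x)\text{ if }\varphi_j(x)=0,\qquad\chi_j=1\text{ near }\Xi(x)\text{ if }\varphi_j(x)\geq1/N.
\end{equation}
The second alternative occurs for at least one $j\in S(x)$.

\medskip

We now define the extension. For $p,q\in\G$ and $t\in\R$, let
\[
\mathcal I(p,q,t):=p\cdot\exp\big(t\log(p^{-1}\cdot q)\big).
\]
This is a polynomial map that commutes with left translations and dilations in $(p,q)$. It equals $p$ for $t=0$ and $q$ for $t=1$. Given $P\in\calP$ and a set $S=\{j_1,\ldots,j_k\}$ of indices with $c(j_1)<\cdots<c(j_k)$, define maps $\R^N\to\G$ by
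\[
h_0:=P,\qquad h_l(u):=\mathcal I\big(h_{l-1}(u),P_{j_l}(u),\chi_{j_l}(u)\big),\qquad h_{S,P}:=h_k.
\]
Suppose that
\begin{equation}\label{eq:S}
\{j:\varphi_j(x)>0\}\subset S\subset S(x).
\end{equation}
By \eqref{eq:chi}, the steps with $\varphi_{j_l}(x)=0$ have no effect near $\Xi(x)$, and a step with $\varphi_{j_l}(x)\geq1/N$ erases all earlier ones there. The germ of $h_{S,P}$ at $\Xi(x)$ therefore depends neither on $P$ nor on the set $S$ in \eqref{eq:S}. We put $F:=f$ on $E$ and
\[
F(x):=\jet h_{S,P}(\Xi(x)),\qquad x\in X\setminus E.
\]

This construction has two symmetries, by \eqref{eq:equiv} and the independence of $P$. If $f$ is replaced by $a\cdot f$ with $a\in\J$, then $F$ is replaced by $a\cdot F$. If the distance on $X$ is multiplied by $r$ and $f$ is replaced by $\delta_r\circ f$, with the same points $x_j,y_j$ and the same colours, then $F$ is replaced by $\delta_r\circ F$.

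\medskip

Let $x\notin E$, and let $y\in E$ satisfy $d(x,y)\leq21\sigma(x)$. We claim that
\begin{equation}\label{eq:Fest}
d(F(x),f(y))\lesssim\sigma(x),\qquad\text{and}\qquad d(F(x),F(x'))\lesssim d(x,x')\ \text{ if }d(x,x')\leq\sigma(x).
\end{equation}
By the two symmetries, we may assume that $f(y)=e$ and $\sigma(x)=1$. Then $r_j\approx1$ and $\|(\xi_j,P_j)\|\lesssim1$ for $j\in S(x)$. Let $S:=S(x)\cap S(x')$. The map $h:=h_{S,e}$ has $C^s$ bounds on compact sets that depend only on $D$ and $\G$. By \eqref{eq:partition}, the set $S$ satisfies \eqref{eq:S} both for $x$ and for $x'$, so
\[
F(x)=\jet h(\Xi(x))\qquad\text{and}\qquad F(x')=\jet h(\Xi(x')).
\]
Moreover, $|\Xi(x)|\lesssim1$ and $|\Xi(x)-\Xi(x')|\lesssim d(x,x')$. Thus \eqref{eq:Fest} follows from Lemma \ref{l:jetlip}.

It remains to consider pairs with $d(x,x')>\max\{\sigma(x),\sigma(x')\}$. Choose $y,y'\in E$ with $d(x,y)\leq21\sigma(x)$ and $d(x',y')\leq21\sigma(x')$. The first estimate in \eqref{eq:Fest}, which is trivial for points of $E$, yields
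\[
d(F(x),F(x'))\lesssim\sigma(x)+d(y,y')+\sigma(x')\lesssim d(x,x').\qedhere
\]
\end{proof}

\subsection{Gluing of embeddings}
The next proposition combines an embedding above a variable scale $\theta$ with embeddings below that scale. No regularity of $\theta$ is required.

\begin{proposition}\label{p:glue}
Let $D,L\geq1$, and let $\G$ be a graded group of depth at most $s$. There are a constant $L'$ and a Carnot group $\G'$ of step at most $s$ with the following property. Assume that $X$ is $D$-doubling, and that $\theta:X\to[0,\infty)$ and $\Phi:X\to\G$ satisfy:
\begin{enumerate}
\item for all $x,y\in X$,
\[
d(\Phi(x),\Phi(y))\leq L\big(d(x,y)+\theta(x)\big),\qquad d(x,y)\leq L\big(d(\Phi(x),\Phi(y))+\theta(x)\big);
\]
\item if $\theta(x)>0$, then $B(x,\theta(x)/L)$ admits an $L$-bi-Lipschitz embedding into $\G$.
\end{enumerate}
Then $X$ admits an $L'$-bi-Lipschitz embedding into $\G'$.
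\end{proposition}

\begin{proof}
All constants depend only on $D$, $L$, and $\G$. The function
\[
\tau(x):=\inf_{z\in X}\big(\theta(z)+d(x,z)\big)
\]
is $1$-Lipschitz, and $\tau\leq\theta$. Apply (1) to the pairs $(z,x)$ and $(z,y)$, use the triangle inequality, and take the infimum over $z$. This shows that (1) remains true with $\tau$ in place of $\theta$ and $2L^2$ in place of $L$. Let $x_j$, $r_j$ be given by Lemma \ref{l:cover} for $\sigma:=\tau/(20L)$, and let $\J\supset\G$ be given by Theorem \ref{t:ext}.

We first treat large distances. Distinct points $x,y$ of the set
\[
E:=\{\tau=0\}\cup\bigcup_j\{x_j\}
\]
satisfy $d(x,y)\geq\sigma(x)$. Hence $\Phi|_E$ is Lipschitz, and it has a Lipschitz extension $F_0:X\to\J$. Every $x\in X$ lies within distance $\lesssim\tau(x)$ of a point of $E$, so $d(F_0(x),\Phi(x))\lesssim\tau(x)$. It follows that
\begin{equation}\label{eq:F0}
d(x,y)\leq C_2\big(d(F_0(x),F_0(y))+\tau(x)\big)\qquad\text{if }\tau(y)\leq\tau(x).
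\end{equation}

For small distances, colour the indices as in Lemma \ref{l:cover} (2) with $A:=12+44C_2L$, and let $N'$ be the number of colours. Since $4r_j\leq\theta(x_j)/L$, there are $L$-bi-Lipschitz maps $f_j:4B_j\to\G$ with $f_j(x_j)=e$. Let $i\neq j$ have the same colour, and let $x\in4B_i$ and $y\in4B_j$. As $6B_i\cap6B_j=\emptyset$, we have $d(x,y)\geq2\max\{r_i,r_j\}$, and so
\[
d(f_i(x),f_j(y))\leq4L(r_i+r_j)\leq4L\,d(x,y).
\]
By Theorem \ref{t:ext}, there is thus for each colour $c$ a Lipschitz map $F_c:X\to\J$ that agrees with $f_j$ on $4B_j$ whenever $c(j)=c$. We also define the $1$-Lipschitz functions
\[
g_c:=\sum_{c(j)=c}\max\{0,3r_j-d(\cdot,x_j)\},
\]
and we set
\[
F:=(F_0,F_1,\ldots,F_{N'},\tau,g_1,\ldots,g_{N'}):X\to\G':=\J^{N'+1}\times\R^{N'+1}.
\]

The map $F$ is Lipschitz. For the lower bound, let $x\neq y$ and $\tau(y)\leq\tau(x)$. If $d(x,y)\geq2C_2\tau(x)$, then \eqref{eq:F0} suffices. Assume therefore that $d(x,y)<2C_2\tau(x)$. If $\tau(y)\leq\tau(x)/2$, then $\tau(x)-\tau(y)\gtrsim d(x,y)$.

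In the remaining case $\tau(x)/2<\tau(y)\leq\tau(x)$, choose $j$ with $x\in2B_j$, and put $c:=c(j)$. If $y\in4B_j$, then $d(F_c(x),F_c(y))\gtrsim d(x,y)$. If $y\notin4B_j$, we claim that $g_c(y)=0$. Otherwise $y\in3B_i$ for some $i\neq j$ of colour $c$. Then \eqref{eq:sigma} gives $\frac14\leq r_i/r_j\leq4$ and $\tau(x)\leq22Lr_j$, whence
\[
d(x_i,x_j)\leq3r_i+2r_j+44C_2Lr_j\leq A\max\{r_i,r_j\}.
\]
This contradicts the choice of the colours. Therefore $g_c(x)-g_c(y)\geq r_j\gtrsim\tau(x)\gtrsim d(x,y)$.
\end{proof}

\section{Embedding results}\label{s:embedding}

\subsection{Scaling maps}\label{ss:scaling}
It is convenient to work in a periodic model. Let $x$ be a point at which $M$ has step at most $s$. Choose a chart centred at $x$ whose image contains $[-\frac12,\frac12]^n$, and in which the step is at most $s$ everywhere. Let $0\leq\zeta\leq1$ be a smooth function, supported in $(-\frac12,\frac12)^n$, with $\zeta=1$ near $0$. Extend the vector fields $\zeta W_j$ and $(1-\zeta)\partial_l$ periodically to $\R^n$. The resulting structure has step at most $s$ everywhere. Since $d$ induces the manifold topology, the two distances agree on a small ball around $x$.

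In Sections \ref{ss:scaling} and \ref{ss:flags} we therefore assume that $M=\R^n$, that the $W_j$ are $\Z^n$-periodic, and that the step is at most $s$ everywhere. Constants may depend on these vector fields. Let $Y_1,\ldots,Y_q$ be the list of iterated brackets of length at most $s$, including the $W_j$, and let $d_j$ be the length of $Y_j$. For $I=(i_1,\ldots,i_n)\in\{1,\ldots,q\}^n$, set
\[
\lambda_I:=\det(Y_{i_1},\ldots,Y_{i_n}),\qquad\deg I:=\sum_ad_{i_a},\qquad\Lambda(x,r):=\max_I|\lambda_I(x)|r^{\deg I}>0.
\]
We write $\mathbb B_\eta$ for the Euclidean ball of radius $\eta$ around $0$ in $\R^n$.

The following theorem is due to Nagel, Stein, and Wainger. Parts (1) and (2) follow from \cite[Theorems 4 and 1]{NSW}, and part (3) is contained in the formulation given in \cite[Theorem 7.1]{SS}. By periodicity, the constants are uniform on all of $\R^n$.

\begin{thm}[Scaling theorem]\label{t:NSW}
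There are $r_0\in(0,1]$ and constants $C,D,C^{(k)}$ such that the following holds for all $x\in\R^n$ and $0<r\leq r_0$.
\begin{enumerate}
\item If $y=\exp\big(\sum_ja_jr^{d_j}Y_j\big)(x)$ with $|a_j|\leq1$, then $d(x,y)\leq Cr$.
\item The ball $B(x,r)$ is $D$-doubling.
\item There is a smooth diffeomorphism $\Psi_{x,r}$ from $\mathbb B_1$ onto an open subset of $\R^n$, with $\Psi_{x,r}(0)=x$, such that the vector fields $Y_j^{x,r}:=\Psi_{x,r}^*(r^{d_j}Y_j)$ satisfy
\[
\|Y_j^{x,r}\|_{C^k(\mathbb B_1)}\leq C^{(k)}\ \text{ for all }k,\qquad\max_I\big|\det(Y^{x,r}_{i_1},\ldots,Y^{x,r}_{i_n})(0)\big|\geq1/C.
\]
\end{enumerate}
\end{thm}

\begin{definition}
Let $\varepsilon\in(0,1]$. A triple $(x,r,I)$ with $0<r\leq r_0$ is \emph{$\varepsilon$-good} if
\[
|\lambda_I(x)|r^{\deg I}\geq\varepsilon\Lambda(x,r).
\]
\end{definition}

\begin{lemma}\label{l:chart}
For every $\varepsilon\in(0,1]$ there are $0<\eta<\eta'<1$ such that the following holds, with constants that do not depend on the triple. Let $(x,r,I)$ be $\varepsilon$-good, and let $\Psi:=\Psi_{x,r}$.
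\begin{enumerate}
\item On $\Psi(\mathbb B_\eta)$ we have $\lambda_I\neq0$ and $|\lambda_{I'}|r^{\deg I'}\lesssim_\varepsilon|\lambda_I|r^{\deg I}$ for all $I'$.
\item For $v\in\mathbb B_\eta$, the map $\mathbf e_v(u):=\exp\big(\sum_au_aY^{x,r}_{i_a}\big)(v)$ is a diffeomorphism from $\mathbb B_{\eta'}$ onto a subset of $\mathbb B_1$ that contains $\mathbb B_\eta$. The derivatives of $\mathbf e_v(u)$ on $\mathbb B_\eta\times\mathbb B_{\eta'}$, and those of $\mathbf e_v^{-1}(v')$ on $\mathbb B_\eta\times\mathbb B_\eta$, are bounded in terms of their order and $\varepsilon$.
\item For every $\kappa\in(0,1)$ there is $c=c(\kappa)>0$ with $B(x,cr)\subset\Psi(\mathbb B_\kappa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The determinant of the fields $Y_j^{x,r}$ indexed by $I'$ equals $r^{\deg I'}(\lambda_{I'}\circ\Psi)/\det D\Psi$. All these determinants are bounded in $C^1$, and the one for $I$ has modulus at least $\varepsilon/C$ at $0$. This gives (1). Part (2) follows from the smooth dependence of flows on parameters and the inverse function theorem, since $D\mathbf e_v(0)$ has the columns $Y_{i_a}^{x,r}(v)$. Finally, the fields $\Psi^*(rW_j)$ are uniformly bounded. A curve as in \eqref{eq:CC} that starts at $x$ therefore needs length $\gtrsim\kappa r$ to leave $\Psi(\mathbb B_\kappa)$, which proves (3).
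\end{proof}

\subsection{Embedding above the transition scale}\label{ss:flags}
Fix $I$, and put $w_a:=d_{i_a}$. For multi-indices $\alpha\in\N_0^n$, write $w(\alpha):=\sum_aw_a\alpha_a$, and let $\calA:=\{\alpha:w(\alpha)\leq s\}$. We consider real matrices indexed by $\calA\times\calA$. Such a matrix $\sL$ is \emph{lower triangular} if $\sL_{\alpha\beta}=0$ for $w(\alpha)<w(\beta)$.

Let $\U_I$ be the group of matrices $\sU$ that agree with the identity matrix in all entries $(\alpha,\beta)$ with $w(\alpha)\geq w(\beta)$. It is a graded group of depth at most $s$, in which the entry $(\alpha,\beta)$ has weight $w(\beta)-w(\alpha)$. For an arbitrary matrix $\sA$, define
\[
\nu(\sA):=\max_{w(\alpha)<w(\beta)}|\sA_{\alpha\beta}|^{1/(w(\beta)-w(\alpha))}.
\]
By homogeneity and compactness, $\nu\approx\|\cdot\|$ on $\U_I$. If $\sL,\sL'$ are lower triangular and the entries of $\sL,\sL',\sA$ are $\lesssim1$, then
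\begin{equation}\label{eq:nu}
\nu(\sL\sA\sL')\lesssim\nu(\sA).
\end{equation}
Indeed, for $w(\alpha)<w(\beta)$, the entry $(\sL\sA\sL')_{\alpha\beta}$ involves only entries $\sA_{\alpha'\beta'}$ with $w(\alpha')\leq w(\alpha)$ and $w(\beta')\geq w(\beta)$. These are $\lesssim\nu(\sA)^{w(\beta)-w(\alpha)}$, because $\nu(\sA)\lesssim1$.

\begin{proposition}\label{p:flag}
For every $\varepsilon\in(0,1]$ there are $c,\varepsilon'\in(0,1]$ and $L\geq1$ with the following property. Let $(x_0,R,I)$ be $\varepsilon$-good, and let $X:=B(x_0,cR)$. Then $\lambda_I\neq0$ on $X$. For $x\in X$, define the \emph{transition scale}
\[
\theta(x):=\min\Big\{R,\ \max_{\deg I'<\deg I}\Big|\frac{\lambda_{I'}(x)}{\lambda_I(x)}\Big|^{1/(\deg I-\deg I')}\Big\},
\]
where the maximum over the empty set is $0$.
\begin{enumerate}
\item If $\theta(x)>0$, then $(x,\theta(x),I')$ is $\varepsilon'$-good for some $I'$ with $\deg I'<\deg I$.
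\item There is a smooth map $\Phi:X\to\U_I$ such that
\[
L^{-1}d(x,y)\leq d(\Phi(x),\Phi(y))\leq L\big(d(x,y)+\theta(x)\big),\qquad x,y\in X.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
All constants may depend on $\varepsilon$, but not on $(x_0,R,I)$. Let $\Psi$, $\eta$, and $\mathbf e_v$ be associated to $(x_0,R,I)$ as in Lemma \ref{l:chart}. We will decrease $c$ a finite number of times. By part (3) of that lemma, this allows us to assume that $\Psi^{-1}(X)$ lies in a ball $\mathbb B_\kappa$ as small as we wish. By part (1), there is $\varepsilon'\in(0,1]$ such that
\begin{equation}\label{eq:higher}
\varepsilon'|\lambda_{I'}(x)|r^{\deg I'}\leq|\lambda_I(x)|r^{\deg I}\qquad\text{if }x\in X,\ r\leq R,\text{ and }\deg I'\geq\deg I.
\end{equation}

Let $r=\theta(x)>0$, and choose $I'$ so as to maximize $|\lambda_{I'}(x)|r^{\deg I'}$ subject to $\deg I'<\deg I$. By the definition of $\theta$, this maximum is at least $|\lambda_I(x)|r^{\deg I}$. Together with \eqref{eq:higher}, this proves (1). If instead $\theta(x)\leq r<R$, then $|\lambda_{I'}(x)|r^{\deg I'}\leq|\lambda_I(x)|r^{\deg I}$ for all $I'$ of smaller degree. Hence
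\begin{equation}\label{eq:goodabove}
(x,r,I)\text{ is }\varepsilon'\text{-good}\qquad\text{if }r>0\text{ and }\theta(x)\leq r<R.
\end{equation}

\medskip

\emph{Construction of $\Phi$.} Define
\[
\calE_x(u):=\exp\Big(\sum_au_aR^{w_a}Y_{i_a}\Big)(x),\qquad\Delta_tu:=(t^{w_1}u_1,\ldots,t^{w_n}u_n).
\]
Thus $\calE_{\Psi(v)}=\Psi\circ\mathbf e_v$ near $0$. On $\Psi(\mathbb B_\eta)$ consider the monomials
\[
f_\beta:=(\mathbf e_0^{-1}\circ\Psi^{-1})^\beta,\qquad\beta\in\calA.
\]
By Lemma \ref{l:chart} (2), there is $\kappa\in(0,\eta)$ such that the functions $(v,u)\mapsto f_\beta(\calE_{\Psi(v)}(u))$ are defined on $\mathbb B_\kappa\times\mathbb B_\kappa$ and have uniformly bounded derivatives of each order. We assume that $X\subset\Psi(\mathbb B_\kappa)$, and we set
\[
\sM(x)_{\alpha\beta}:=\frac1{\alpha!}\,\partial^\alpha(f_\beta\circ\calE_x)(0),\qquad\alpha,\beta\in\calA,\ x\in X.
\]
Then $\sM(x_0)$ is the identity matrix. If $c$ is small, $\sM(x)$ is so close to the identity that it has a factorization
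\[
\sM(x)=\sL(x)\sU(x),\qquad\sL(x)\text{ lower triangular},\quad\sU(x)\in\U_I,
\]
in which both factors are smooth in $x$ and bounded, together with their inverses. We define
\[
\Phi(x):=\delta_R\big(\sU(x)^{-1}\big).
\]

Fix distinct points $x,y\in X$, and let
\[
\sT:=\sM(y)\sM(x)^{-1}=\sL(y)\,\sU(y)\sU(x)^{-1}\,\sL(x)^{-1}.
\]
Applying \eqref{eq:nu} in both directions, we find that
\begin{equation}\label{eq:PhiT}
d(\Phi(x),\Phi(y))=R\,\|\sU(y)\sU(x)^{-1}\|\approx R\,\nu(\sT).
\end{equation}
To interpret $\sT$, put $g_\beta:=\sum_{\gamma\in\calA}f_\gamma\,(\sM(x)^{-1})_{\gamma\beta}$. Then
\begin{equation}\label{eq:T}
\sT_{\alpha\beta}=\frac1{\alpha!}\,\partial^\alpha(g_\beta\circ\calE_y)(0),
\end{equation}
whereas $u^\beta$ is the only monomial of weight at most $s$ in the Taylor expansion of $g_\beta\circ\calE_x$ at $0$, and its coefficient is $1$. We claim that, with $t_0:=\kappa/(2\sqrt n)$,
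\begin{equation}\label{eq:blowup}
\big\|g_\beta(\calE_x(\Delta_tu))-t^{w(\beta)}u^\beta\big\|_{C^s([-1,1]^n)}\lesssim t^{s+1},\qquad0<t\leq t_0.
\end{equation}
To see this, write $g_\beta\circ\calE_x$ as its Taylor polynomial of ordinary degree $s$ plus a remainder $\rho$. All monomials other than $u^\beta$ have bounded coefficients and weight at least $s+1$. For $|\gamma|\leq s$ and $u\in[-1,1]^n$, the remainder satisfies
\[
|\partial^\gamma(\rho\circ\Delta_t)(u)|\lesssim t^{w(\gamma)}\,t^{s+1-|\gamma|}\leq t^{s+1}.
\]
This proves \eqref{eq:blowup}.

\medskip

\emph{The lower bound.} By Lemma \ref{l:chart} (2), we can write $y=\calE_x(\Delta_tu)$ with $\max_a|u_a|=1$ and $|\Delta_tu|\lesssim|\Psi^{-1}(x)-\Psi^{-1}(y)|$. In particular, $t$ is as small as we wish if $c$ is small. Theorem \ref{t:NSW} (1) gives $d(x,y)\lesssim tR$. Choose $a$ with $|u_a|=1$, and let $\beta$ be the $a$-th unit multi-index, which belongs to $\calA$. By \eqref{eq:T} and \eqref{eq:blowup},
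\[
|\sT_{0\beta}|=|g_\beta(y)|\geq t^{w_a}-Ct^{s+1}\geq\tfrac12t^{w_a}.
\]
Hence $\nu(\sT)\geq t/2$, and the lower bound follows from \eqref{eq:PhiT}.

\medskip

\emph{The upper bound.} Let $\tilde\eta<\tilde\eta'$ be the constants of Lemma \ref{l:chart} for $\varepsilon'$, and let $A:=1+1/c(\tilde\eta)$, with $c(\cdot)$ as in part (3) of that lemma. Put
\[
r:=A\big(d(x,y)+\theta(x)\big),\qquad t:=r/R.
\]
By \eqref{eq:PhiT}, it suffices to show that $\nu(\sT)\lesssim t$. Since $\sT$ is bounded, we may assume that $t\leq t_0$. Then $(x,r,I)$ is $\varepsilon'$-good by \eqref{eq:goodabove}. Let $\tilde\Psi:=\Psi_{x,r}$ and $\tilde{\mathbf e}_v$ be the maps associated to this triple in Lemma \ref{l:chart}. By the choice of $A$, we have $y=\tilde\Psi(v)$ for some $v\in\mathbb B_{\tilde\eta}$. Since $r^{w_a}=t^{w_a}R^{w_a}$,
\[
\tilde\Psi\circ\tilde{\mathbf e}_0=\calE_x\circ\Delta_t\qquad\text{and}\qquad\tilde\Psi\circ\tilde{\mathbf e}_v=\calE_y\circ\Delta_t\qquad\text{on }\mathbb B_{\tilde\eta'}.
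\]
The first identity shows that $g_\beta\circ\tilde\Psi=g_\beta\circ\calE_x\circ\Delta_t\circ\tilde{\mathbf e}_0^{-1}$ on $\mathbb B_{\tilde\eta}$. Thus \eqref{eq:blowup} and the bounds for $\tilde{\mathbf e}_0^{-1}$ imply
\[
\|g_\beta\circ\tilde\Psi\|_{C^s(\mathbb B_{\tilde\eta})}\lesssim t^{w(\beta)}.
\]
Every $\alpha\in\calA$ has $|\alpha|\leq s$. The second identity, \eqref{eq:T}, and the chain rule therefore give
\[
t^{w(\alpha)}\,\alpha!\,|\sT_{\alpha\beta}|=\big|\partial^\alpha(g_\beta\circ\tilde\Psi\circ\tilde{\mathbf e}_v)(0)\big|\lesssim t^{w(\beta)}.
\]
Hence $\nu(\sT)\lesssim t$, as required.
\end{proof}

\subsection{Embedding of general sub-Riemannian manifolds}

\begin{proof}[Proof of Theorem \ref{t:main}]
We start in the periodic model, where we prove the following statement by induction on the integer $Q$.

\begin{itemize}
\item[$(\mathrm E_Q)$] For every $\varepsilon\in(0,1]$ there are $c>0$, $L\geq1$, and a Carnot group $\G$ of step at most $s$ such that $B(x_0,cR)$ admits an $L$-bi-Lipschitz embedding into $\G$ whenever $(x_0,R,I)$ is $\varepsilon$-good and $\deg I\leq Q$.
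\end{itemize}

For $Q<n$ there is no such $I$. Assume $(\mathrm E_{Q-1})$, and let $(x_0,R,I)$ be $\varepsilon$-good with $\deg I\leq Q$. Let $X$, $\theta$, $\Phi$, and $\varepsilon'$ be as in Proposition \ref{p:flag}, and let $c_*$, $L_*$, $\G_*$ be provided by $(\mathrm E_{Q-1})$ for $\varepsilon'$. By Proposition \ref{p:flag} (1), the ball $B(x,c_*\theta(x))$ admits an $L_*$-bi-Lipschitz embedding into $\G_*$ for every $x\in X$ with $\theta(x)>0$. The space $X$ is $D$-doubling by Theorem \ref{t:NSW} (2).

Together with Proposition \ref{p:flag} (2), this verifies the hypotheses of Proposition \ref{p:glue} for the product of $\G_*$ and the finitely many groups $\U_{I'}$, $I'\in\{1,\ldots,q\}^n$. Neither this product nor the constants depend on $(x_0,R,I)$. Thus $(\mathrm E_Q)$ follows.

For every $x_0$ there is an $I$ such that $(x_0,r_0,I)$ is $1$-good, and $\deg I\leq ns$. By $(\mathrm E_{ns})$, every point of the periodic model has a neighbourhood that embeds into a Carnot group of step at most $s$.

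We return to the compact set $K$, which we may assume to have more than one point. It is covered by finitely many open sets that admit such embeddings; in particular, $K$ is doubling. Let $\G$ be the product of the corresponding targets. By Lebesgue's number lemma, there is $L$ such that every ball in $K$ of radius $\diam(K)/L$ admits an $L$-bi-Lipschitz embedding into $\G$. A final application of Proposition \ref{p:glue}, with $\Phi\equiv e$ and $\theta\equiv\diam K$, completes the proof.
\end{proof}

\subsection{Embedding of equiregular manifolds}
In the equiregular case the transition scale vanishes, and it only remains to cut off the maps $\Phi$ smoothly. Jets of one variable are enough for this.

\begin{proof}[Proof of Theorem \ref{t:nash}]
Fix $x_0\in M$, and pass to the periodic model around $x_0$. The number $\min\{\deg I:\lambda_I(x)\neq0\}$ is determined by the dimensions of the spans of the brackets of length at most $i$, $1\leq i\leq s$. It is therefore constant near $x_0$. Choose $I$ attaining this minimum at $x_0$. Then $(x_0,r_0,I)$ is $\varepsilon$-good for some $\varepsilon>0$, and $\theta=0$ near $x_0$. Proposition \ref{p:flag} yields an open neighbourhood $O\subset M$ of $x_0$ and a smooth bi-Lipschitz map $\Phi:O\to\U_I$. After shrinking $O$, we may assume that $\Phi$ is bounded.

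Let $\chi:M\to[0,1]$ be smooth and compactly supported in $O$, with $\chi=1$ on a neighbourhood $O'$ of $x_0$. For $x\in O$ define
\[
h_x(t):=\delta_t\Phi(x),\quad t\in\R,\qquad\text{and}\qquad\hat\Phi(x):=\jet h_x(\chi(x))\in\J_1(\U_I).
\]
The map $\hat\Phi$ is smooth by Lemma \ref{l:taylor}. Since $(h_x)_i(t)=t^i\Phi(x)_i$, we have $T_0h_x=e$, and so $\hat\Phi(x)=e$ if $\chi(x)=0$. Hence $\hat\Phi$ extends smoothly to $M$ by the value $e$.

Let $x,y\in O$ with $r:=d(x,y)>0$, and write $\hat\Phi(x)=(\chi(x),P)$ and $\hat\Phi(y)=(\chi(y),P')$. We have $|\chi(x)-\chi(y)|\lesssim r$. For $|t-\chi(x)|\leq r$, Lemma \ref{l:jetlip} and \eqref{eq:norm} give
\[
d(P(t),P'(t))\lesssim r+d(\delta_t\Phi(x),\delta_t\Phi(y))\lesssim r.
\]
By Lemma \ref{l:dist} (2), $\hat\Phi$ is Lipschitz on $O$. It is thus locally Lipschitz on $M$, and Lipschitz by compactness. If $x,y\in O'$, then $P(1)=\Phi(x)$ and $P'(1)=\Phi(y)$. Lemma \ref{l:dist} (1) now shows that $\hat\Phi$ is bi-Lipschitz on $O'$.

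Cover $M$ by finitely many sets $O'$, and let $F_1:M\to\G_1$ be the product of the corresponding maps $\hat\Phi$. It is smooth, Lipschitz, and locally bi-Lipschitz. Smooth curves of finite length in $\G_1$ are horizontal, so $dF_1$ maps $H$ into the horizontal bundle. Let $g$ and $g_1$ be the sub-Riemannian metrics of $M$ and $\G_1$. For small $t>0$, the form $g-t^2F_1^*g_1$ is positive definite on $H$, and we extend it to a Riemannian metric on $M$. By Nash's theorem \cite{Nash}, this metric is induced by a smooth embedding $\iota:M\to\R^l$. Then
\[
F:=(\delta_t\circ F_1,\iota):M\to\G_1\times\R^l
\]
is a smooth embedding, and $dF$ is isometric on $H$. Being injective and locally bi-Lipschitz on a compact space, $F$ is bi-Lipschitz.
\end{proof}

\begin{remark}\label{r:sharp}
Assume that $M$ is equiregular of step exactly $s$, and that an open subset of $M$ admits a bi-Lipschitz embedding into a Carnot group $\G$. Blowing up, we obtain a bi-Lipschitz embedding into $\G$ of a tangent cone of $M$, which is a Carnot group of step $s$ \cite{Bellaiche}. Its Pansu differential \cite{Pansu} is an injective homomorphism, so $\G$ has step at least $s$.

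Equiregularity cannot be omitted from Theorem \ref{t:nash}. Consider the Grushin plane, with $W_1=\partial_x$ and $W_2=x\partial_y$, and a Lipschitz map $F$ of class $C^1$ from a neighbourhood of the origin to a Carnot group. Then $\partial_yF$ is horizontal for $x\neq0$, and by continuity also for $x=0$. Thus $F$ maps compact segments of the $y$-axis, which have infinite length, to curves of finite length, and it is not bi-Lipschitz. Compactness cannot be omitted from either theorem, since the hyperbolic plane is not doubling.
\end{remark}

\section{Applications}\label{s:appl}

\subsection{Consequences of the embedding theorem}
The first application covers the whole Grushin plane, the Martinet space, and more generally the nilpotent approximation of any sub-Riemannian manifold at any point.

\begin{cor}
Let $M$ be a sub-Riemannian manifold with step at most $s$ at a point $o$. Assume that for every $t>0$ there is a bijection $\varpi_t:M\to M$ that fixes $o$ and multiplies distances by $t$. Then all of $M$ admits a bi-Lipschitz embedding into a Carnot group of step at most $s$.
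\end{cor}

\begin{proof}
By Theorem \ref{t:main}, there is a bi-Lipschitz map $F:B(o,r)\to\G$ with $F(o)=e$ for some $r>0$. The maps $\delta_k\circ F\circ\varpi_k^{-1}:B(o,kr)\to\G$, $k\in\N$, are uniformly bi-Lipschitz and send $o$ to $e$. Since $M$ is separable and $\G$ is proper, a subsequence converges pointwise to a bi-Lipschitz embedding of $M$.
\end{proof}

Theorem \ref{t:main} also transfers metric results from Carnot groups to all sub-Riemannian manifolds. We record two examples, and refer to \cite{MN} for the definition of Markov convexity.

\begin{cor}
Let $K$ and $s$ be as in Theorem \ref{t:main}.
\begin{enumerate}
\item There are $l\in\N$ and $C\geq1$ such that, for every $\varepsilon\in(0,\frac12)$, the snowflake $(K,d^{1-\varepsilon})$ embeds into $\R^l$ with distortion at most $C\varepsilon^{-1/2}$.
\item The space $(K,d)$ is Markov $2s$-convex.
\end{enumerate}
\end{cor}

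\begin{proof}
Both properties pass to subsets and are bi-Lipschitz invariant. For Carnot groups, (1) is a theorem of Ryoo \cite{Ryoo}, which extends that of Tao \cite{Tao} for $\He^1$. For Carnot groups of step at most $s$, (2) is a theorem of Gartland \cite{Gartland}.
\end{proof}

\subsection{A consequence of the extension theorem}
For torsion-free groups of class two, the next statement follows from Young's work on central powers \cite{Young}.

\begin{cor}
Every finitely generated nilpotent group $\Gamma$ of class $s$ is a subgroup of a finitely generated nilpotent group of class $s$ whose Dehn function is at most quadratic.
\end{cor}

\begin{proof}
The group $\Gamma$ is residually finite and has finite torsion subgroup. It therefore embeds into the product of a finite quotient and a torsion-free quotient, and we may assume that $\Gamma$ is torsion-free. By Jennings' theorem \cite{Jennings}, $\Gamma$ acts faithfully on $\mathbb Q\Gamma/\mathfrak a^{s+1}$, where $\mathfrak a$ is the augmentation ideal. In a basis adapted to the powers of $\mathfrak a$, this embeds $\Gamma$ into the rational points of a group $\G$ of block unitriangular matrices, which is graded of depth at most $s$.

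Let $\J=\J_N(\G)$ be given by Theorem \ref{t:ext} for the doubling constant of $\R^2$. The monomial basis from Lemma \ref{l:carnot} defines a rational structure on $\J$ that extends the one on $\G$. As a finitely generated group of rational points, $\Gamma$ lies in a cocompact lattice $\Gamma'$ of $\J$, see \cite[Chapter II]{Raghunathan}.

Fix a finite generating set of $\Gamma'$. A word of length $k$ that represents the identity defines a map $\partial[0,k]^2\to\J$ with Lipschitz constant $\lesssim1$, which takes the integer points to the prefixes of the word. Extend it to $[0,k]^2$ by Theorem \ref{t:ext}, and replace the value at each interior integer point by a nearest element of $\Gamma'$. The values at adjacent integer points then have bounded distance in the word metric. Hence the word is a product of at most $k^2$ conjugates of relations of bounded length.
\end{proof}

\end{document}
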